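\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\eps{\varepsilon}
\newcommand\Id{{\rm Id}}
\newcommand\dist{{\rm dist}}
\newcommand\dv{{\rm div}\,}
\newcommand\tr{{\rm tr}\,}
\newcommand\dy{\,{\rm d}y}
\newcommand\ms{\mathfrak m_s}

\title[Non-uniqueness at the Sobolev regularity of shocks]{Non-uniqueness for the Euler equations at the Sobolev regularity of shocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
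We consider the two-dimensional isentropic Euler equations with Riemann data generating two shocks, and we construct infinitely many entropy solutions which belong to $W^{s,p}_{\rm loc}$ for all $sp<1$. These are all the spaces of this scale which contain the shocks themselves. For the incompressible equations we obtain bounded, locally dissipative solutions with the same regularity. This is sharp, since bounded solutions in $BV$ conserve energy. Both results follow from a version with optimal regularity of a convex integration lemma of De Lellis and Sz\'ekelyhidi. The main tool is a linearization around piecewise constant exact states, in which small errors are absorbed by thin layers of a distant phase. It resembles the two-well linearization of Davoli and Friedrich.
\end{abstract}
\maketitle

\section{Introduction}

When two streams of gas collide, they generate shock waves, across which density and velocity jump. The equations of gas dynamics must therefore be understood in a weak sense, and an entropy inequality is added in order to discard unphysical jumps. In more than one space dimension this inequality does not single out one solution.

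In this paper we ask whether uniqueness can be restored by requiring solutions to have as much fractional differentiability as a shock. We show that it cannot. We first introduce the equations and recall what is known, and then we describe the results.

The isentropic flow of a gas in the plane, with density $\rho>0$, velocity $v$, and pressure $\pi(\rho)=\rho^\gamma$, $\gamma\ge1$, is governed by
\begin{equation}\label{eq:comp}
\partial_t\rho+\dv(\rho v)=0,\qquad \partial_t(\rho v)+\dv(\rho v\otimes v)+\nabla \pi(\rho)=0 .
\end{equation}
Let $E:=\rho\, e(\rho)+\frac12\rho|v|^2$, where $\rho^2e'(\rho)=\pi(\rho)$. A bounded weak solution is an \emph{entropy solution} if
\begin{equation}\label{eq:entropy}
\partial_tE+\dv\big((E+\pi(\rho))v\big)\le0 .
\end{equation}
Both \eqref{eq:comp} and \eqref{eq:entropy} are meant in the weak form on $[0,\infty)\times\R^2$ which includes the initial datum. We consider \emph{Riemann data}, equal to constants $(\rho^\pm,v^\pm)$ on $\{\pm x_2>0\}$. The classical self-similar solution consists of two shocks if
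\begin{equation}\label{eq:twoshocks}
v_1^+=v_1^-,\qquad v_2^+-v_2^-<-\sqrt{\frac{(\rho^+-\rho^-)(\pi(\rho^+)-\pi(\rho^-))}{\rho^+\rho^-}} .
\end{equation}

Non-uniqueness of entropy solutions was discovered by {\sc C.~De Lellis} and {\sc L.~Sz\'ekelyhidi} \cite{DLS2}, on the basis of their reformulation \cite{DLS1} of the incompressible equations
\begin{equation}\label{eq:incomp}
\dv v=0,\qquad \partial_tv+\dv(v\otimes v)+\nabla\pi=0
\end{equation}
as a differential inclusion. It was extended to Riemann data by {\sc E.~Chiodaroli}, {\sc C.~De Lellis}, and {\sc O.~Kreml} \cite{CDK}, to all data satisfying \eqref{eq:twoshocks} in \cite{CK}, and to data with one shock in \cite{KM}. These solutions are bounded, but to our knowledge no fractional differentiability has been obtained for them. {\sc V.~Giri} and {\sc H.~Kwon} \cite{GK} have found non-unique entropy solutions which are H\"older continuous with exponent below $1/7$, in three dimensions and for initial data produced by the construction.

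A shock belongs to $W^{s,p}_{\rm loc}$, where $s\in(0,1)$ and $p\in[1,\infty)$, if and only if $sp<1$. Our first result shows that non-uniqueness persists in this whole range.

\begin{theorem}[Riemann problem]\label{thm:intro1}
For all Riemann data satisfying \eqref{eq:twoshocks} there are infinitely many entropy solutions of \eqref{eq:comp}, with density bounded away from zero, such that
\[
(\rho,v)\in W^{s,p}_{\rm loc}([0,\infty)\times\R^2)\qquad\text{for all $s\in(0,1)$ and $p\in[1,\infty)$ with } sp<1 .
\]
\end{theorem}

Thus no condition in this scale which admits the classical solution can select it. By adding variables on which the solutions do not depend, the same holds in higher dimensions. Uniqueness in $BV$ is not decided by our result.

For \eqref{eq:incomp}, the regularity of solutions which do not conserve energy is the subject of Onsager's conjecture. Energy is conserved if $v$ has more than one third of a derivative in $L^3$, see \cite{CET}. Non-conservative solutions with any H\"older exponent below $1/3$ were built by {\sc P.~Isett} \cite{Isett} in three dimensions (see also \cite{BDSV}), and by {\sc V.~Giri} and {\sc R.-O.~Radu} \cite{GR} in two. The intermittent schemes in \cite{BMNV,NV} reach $H^s$ for every $s<1/2$, and \cite{GKN} reaches every exponent below $1/3$ in $L^3$ together with the local energy inequality. These three works are set in three dimensions and do not assert that the velocity is bounded. On the other side, {\sc L.~De Rosa} and {\sc M.~Inversi} \cite{DRI} proved that bounded solutions in $BV$ conserve energy. Our second result shows that their theorem is sharp, already in the plane.

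\begin{theorem}[Simplified result for incompressible flows]\label{thm:intro2}
There is a nontrivial bounded weak solution $(v,\pi)$ of \eqref{eq:incomp} with compact support in $\R\times\R^2$ which belongs to $W^{s,p}(\R^3)$ for all $sp<1$. For $t>0$ it satisfies the local energy inequality, and its kinetic energy is strictly decreasing on $(0,1)$.
\end{theorem}

In particular, one and the same bounded solution lies in $L^1_tW^{s,1}_x$, in $L^2_tH^{s/2}_x$, and in $L^3_tW^{s/3,3}_x$ for every $s<1$. Our estimates are in space-time. In contrast to the works just cited, we do not obtain spatial estimates which are uniform in time.

The idea behind the proof has an analogue in solid-solid phase transitions. In \cite{DF}, {\sc E.~Davoli} and {\sc M.~Friedrich} decompose a deformation into an exact stress-free state on each piece of a partition, and a small rescaled displacement. They linearize on each piece around the phase which is present there. A layer of the opposite phase whose width is comparable to the small parameter survives in the linearized picture as a jump of the displacement, and it costs two interfaces however thin it is. A similar mechanism appears in our construction, the phases being constant flows of unit speed. A state at distance $\eta$ from a phase is corrected by layers of a distant phase with relative width of order $\eta$. Their number does not grow as $\eta\to0$ and their volume vanishes, so their cost in $W^{s,1}$ is a positive power of $\eta$. No theorem of \cite{DF} is needed.

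The differential inclusion and its third-order potential are taken from \cite{DLS1,DLS2}, and the use of iterated laminates follows \cite{MS}. Estimating fractional norms along the generations of a convex integration scheme goes back to {\sc A.~R\"uland}, {\sc C.~Zillinger}, and {\sc B.~Zwicknagl} \cite{RZZ}. They obtained regularity for small $sp$ in models from elasticity, see also \cite{DPR}.

Both theorems are deduced from Theorem \ref{thm:main}, which concerns the differential inclusion. That result is proved by iterating one local construction, stated in Proposition \ref{prop:step}.

Section \ref{sec:known} collects earlier results and explains the obstacles, and Section \ref{sec:main} contains the precise statements. The linearization is carried out in Section \ref{sec:lin}, the local construction in Section \ref{sec:local}, and the iteration in Section \ref{sec:limit}.

\subsection{Notation}
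Points of $\R^3$ are written as $y=(t,x)$. For $a,b\in\R^2$ we set $a^\perp:=(-a_2,a_1)$ and $a\odot b:=a\otimes b+b\otimes a$. Inequalities between symmetric matrices are meant in the sense of quadratic forms. For a bounded open set $\omega\subset\R^3$ and $s\in(0,1)$ we define
\[
d_\omega(y):=\dist(y,\R^3\setminus\omega),\qquad \ms(\omega):=\int_\omega d_\omega^{-s}\dy .
\]
The properties of $\ms$ that we need are listed in Appendix \ref{sec:app}. Unless stated otherwise, $c$ and $C$ denote positive universal constants, and further dependences are shown by subscripts. A \emph{cell} is a parallelepiped $\{|\zeta_i\cdot y|<1,\ i=1,2,3\}$ with $|\zeta_i|\le C$ and $|\det(\zeta_1,\zeta_2,\zeta_3)|\ge c$.

\section{Known results, heuristics, and obstacles}\label{sec:known}

In this section we write the Euler equations as a multiwell problem, recall the results on which we build, and motivate the construction.

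\subsection{The Euler equations as a multiwell problem}
Let $Z$ be the space of pairs $z=(v,u)$, where $v\in\R^2$ and $u$ is a symmetric trace-free $2\times2$ matrix. We consider the linear system
\begin{equation}\label{eq:lin}
\dv v=0,\qquad \partial_tv+\dv u=0 .
\end{equation}
To a state $z\in Z$ we associate the \emph{Reynolds stress} and its trace,
\[
R(z):=\tfrac12\Id+u-v\otimes v,\qquad \eta(z):=\tr R(z)=1-|v|^2 .
\]
The elements of $K:=\{R=0\}$ are called \emph{phases}. A solution of \eqref{eq:lin} with values in $K$ is a sol of \eqref{eq:incomp} with unit speed and constant pressure. The set $U:=\{R>0\}$ is open, bounded, and convex. For $z\in U$ we denote by $\theta(z)\in(0,\frac12]$ the smallest eigenvalue of $R(z)/\eta(z)$. For $N=(b,n)\in Z$ we have the exact expansion
\begin{equation}\label{eq:exp}
R(z+N)=R(z)+R'_v(N)-b\otimes b,\qquad\text{where } R'_v(N):=n-v\odot b .
\end{equation}

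For $\zeta=(\tau,\xi)\in\R\times\R^2$ we set
\[
L(\zeta):=\big(|\xi|^2\xi^\perp,\,-\tau\,\xi\odot\xi^\perp\big)\in Z,
\]
and we write $L\phi:=L(\partial_t,\nabla_x)\phi$ for the corresponding operator of order three. The pair $(b,n)=L(\zeta)$ satisfies $b\cdot\xi=0$ and $\tau b+n\xi=0$. Hence $L\phi$ solves \eqref{eq:lin} for every scalar function $\phi\in W^{3,\infty}(\R^3)$. If $\phi(y)=F(\zeta\cdot y)$, then $L\phi=F'''(\zeta\cdot y)L(\zeta)$.

\subsection{Earlier results}
The following notion is due to \cite{CDK}.

\begin{definition}[Fan subsolutions]\label{def:fan}
An \emph{admissible fan subsolution} for given Riemann data consists of a wedge $\Omega=\{t>0,\ \mu_-t<x_2<\mu_+t\}$, constants $\rho_1,V>0$, and a state $(\bar v,\bar u)\in Z$ satisfying
\begin{equation}\label{eq:sub}
\bar v\otimes\bar v-\bar u<\tfrac{V^2}{2}\Id .
\end{equation}
We require that \eqref{eq:comp} and \eqref{eq:entropy} hold if $(\rho,v)=(\rho^\pm,v^\pm)$ on the two sides of $\Omega$, and if in $\Omega$ the quantities $\rho$, $v$, $v\otimes v$, $|v|^2$ are replaced by $\rho_1$, $\bar v$, $\bar u+\frac{V^2}2\Id$, $V^2$.
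\end{definition}

\begin{theorem}[Existence of fan subsolutions, \cite{CK}]\label{thm:CK}
For all Riemann data satisfying \eqref{eq:twoshocks} there is an admissible fan subsolution.
\end{theorem}

\begin{example}
Let $\gamma=2$, $e(\rho)=\rho$, $\rho^\pm=1$, and $v^\pm=\mp\sqrt2e_2$. One can take $\mu_\pm=\pm\sqrt2$, $\rho_1=2$, $V=1$, and $(\bar v,\bar u)=0$. Indeed, across $\{x_2=\sqrt2t\}$ the triple $(\rho,\rho v_2,E)$ jumps by $(-1,-\sqrt2,-3)$, and its flux in the direction $e_2$ jumps by $\sqrt2$ times this vector. The other interface is symmetric.
\end{example}

The next result is only used to discuss optimality.

\begin{theorem}[Energy conservation in $BV$, \cite{DRI}]\label{thm:DRI}
If $(v,\pi)$ is a bounded weak solution of \eqref{eq:incomp} with $v\in BV_{\rm loc}(\R^3;\R^2)$, then the distribution
\[
\mathcal D(v,\pi):=\partial_t\tfrac{|v|^2}2+\dv\Big(\big(\tfrac{|v|^2}2+\pi\big)v\Big)
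\]
vanishes.
\end{theorem}

The local energy inequality is the condition $\mathcal D(v,\pi)\le0$.

\subsection{Heuristics and obstacles}
This subsection only serves as motivation.

\textbf{(a) Thin residual sets.} Every state in $U$ is a laminate of second order of phases. Suppose that a constant state in a cube could be replaced by phases outside a layer of thickness $h$, and by piecewise constant states of $U$ inside the layer. Repeating the construction in the layer multiplies its cost in $W^{s,1}$ by about $h^{1-s}$. For small $h$ this is a contraction, whatever the value of $s<1$.

\textbf{(b) Phases cannot be reached across a front.} If $k\in K$ and $z-k$ is parallel to $L(\tau,\xi)$, then $\xi\cdot R(z)\xi=0$, so that $z\notin U$. We therefore approach $K$ only at an exponential rate, and every region is modified infinitely often. The cost of correcting a state $z$ must then tend to zero with $\eta(z)$.

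\textbf{(c) Thin layers.} An oscillation between nearby phases has amplitude $\sqrt\eta$. Its localization error is smaller than the available stress $\eta$ only if its frequency is of order $\eta^{-1/2}$, which is too expensive. Layers of a distant phase with relative width $\eta$, which end by becoming thinner, produce errors of order $\eta$. Their frequency can be chosen independently of $\eta$.

\textbf{(d) Two scales.} The fine laminate must stay out of the boundary layer of the coarse one, since otherwise this layer would be cut into too many pieces. We terminate the coarse laminate with the help of plane waves which push both of its states into $U$.

\section{Main results}\label{sec:main}

\subsection{The differential inclusion}
Without assertion (iii), the following theorem is \cite[Lemma 3.7]{CDK}, which goes back to \cite{DLS2}.

\begin{theorem}[Convex integration with optimal regularity]\label{thm:main}
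Let $\Omega\subset\R^3$ be a nonempty bounded open set with $\ms(\Omega)<\infty$ for all $s<1$, for instance a convex one. Let $V>0$, and let $\bar z=(\bar v,\bar u)\in Z$ satisfy \eqref{eq:sub}. Then there are infinitely many $w\in L^\infty(\R^3;Z)$ such that:
\begin{itemize}
\item[(i)] $w$ solves \eqref{eq:lin} in $\R^3$ and vanishes a.e.\ outside $\Omega$;
\item[(ii)] $(v,u):=\bar z+w$ satisfies $v\otimes v-u=\frac{V^2}2\Id$, and hence $|v|=V$, a.e.\ in $\Omega$;
\item[(iii)] $w\in W^{s,p}(\R^3;Z)$ for all $s\in(0,1)$ and $p\in[1,\infty)$ with $sp<1$.
\end{itemize}
\end{theorem}

\begin{remark}[Unbounded sets]\label{rem:unbounded}
If $\Omega$ is convex and unbounded, we apply the theorem in its intersections with the cubes of a unit grid and take the sum. The statement then holds with $W^{s,p}_{\rm loc}$ in (iii).
\end{remark}

\subsection{Consequences for the Euler equations}
Theorem \ref{thm:intro1} follows from Theorem \ref{thm:CK} and the next result.

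\begin{theorem}[Compressible flows]\label{thm:comp}
If Riemann data possess an admissible fan subsolution, then they possess infinitely many entropy solutions which have density in $\{\rho^-,\rho_1,\rho^+\}$ and belong to $W^{s,p}_{\rm loc}([0,\infty)\times\R^2)$ for all $sp<1$.
\end{theorem}

\begin{theorem}[Incompressible flows]\label{thm:incomp}
{\rm (a)} For $\Omega$ as in Theorem \ref{thm:main} there are infinitely many weak solutions of \eqref{eq:incomp} in $\R^3$ which belong to $W^{s,p}(\R^3)$ for all $sp<1$ and satisfy
\[
|v|=\chi_\Omega,\qquad \pi=-\tfrac12\chi_\Omega,\qquad \mathcal D(v,\pi)=\tfrac12\partial_t\chi_\Omega .
\]
{\rm (b)} The vortex sheet ${\rm sign}(x_2)e_1$ is the initial datum of infinitely many bounded weak solutions of \eqref{eq:incomp} which satisfy $\mathcal D(v,\pi)\le0$ and belong to $W^{s,p}_{\rm loc}([0,\infty)\times\R^2)$ for all $sp<1$.
\end{theorem}

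Theorem \ref{thm:intro2} is the case $\Omega=\{|t|+|x|<1\}$ of (a). Part (b) adds regularity to the non-uniqueness result of \cite{Sz}.

\begin{remark}[Optimality]
Since $\partial_t\chi_\Omega\neq0$, Theorem \ref{thm:DRI} shows that no solution as in (a) lies in $BV$. For convex $\Omega$ it does not lie in $W^{s,p}$ with $sp\ge1$ either, because $\chi_\Omega=|v|$ does not.
\end{remark}

\subsection{One step of the scheme}
The core of the paper is the following proposition. It is essential that $\theta$ decreases only by a universal factor, and that no negative power of $\eta$ appears.

\begin{proposition}[Local perturbation]\label{prop:step}
Let $z\in U$, $\eta:=\eta(z)$, $\theta:=\theta(z)$, and $0<\beta\le h\le\frac1{10}$. There exist a cell $D$, a function $\phi\in W^{3,\infty}(\R^3)$ vanishing outside $D$, and an open set $\omega\subset D$ of full measure such that $z':=z+L\phi$ is locally constant in $\omega$ and, for all $s,\alpha\in(0,1)$,
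\begin{align}
&z'\in U\quad\text{and}\quad\theta(z')\ge c\,\theta\quad\text{in }\omega,\label{eq:s1}\\
&\int_\omega|z'-z|\dy\le\theta^{-C}\eta,\label{eq:s2}\\
&\ms(\omega)\le C_s\,\theta^{-C}(\beta h)^{-1},\label{eq:s3}\\
&\int_\omega\eta(z')^\alpha d_\omega^{-s}\dy\le C_{s,\alpha}\,\theta^{-C}\Big(h^{1-s}+\frac{\beta^{1-s}}h\Big)\eta^\alpha .\label{eq:s4}
\end{align}
\end{proposition}

\section{Linearization around the phases}\label{sec:lin}

In this section and in the next one, $z=(v,u)\in U$ is fixed, and $R$, $\eta$, $\theta$ without argument refer to $z$. We first write $z$ as a laminate of second order. Then we show that states close to its phases keep a nondegenerate stress.

\begin{lemma}[Splitting of a state]\label{lem:split}
There exist $\zeta_0\in\R^3$ and $a_-<0<a_+$, with $1\le|\zeta_0|\le C/\theta$ and $c\theta^2\eta\le|a_\pm|\le\theta\eta$, such that the states $z_\pm=(v_\pm,u_\pm):=z+a_\pm L(\zeta_0)$ have the following properties.
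\begin{itemize}
\item[(i)] We have $|v_\pm-v|\le\theta\eta$ and $R(z_\pm)=\eta_\pm m_\pm\otimes m_\pm$, where $\eta/2\le\eta_\pm\le2\eta$ and $m_\pm=\xi_\pm^\perp$ for unit vectors $\xi_\pm$.
\item[(ii)] Set $\zeta_\pm:=(-v_\pm\cdot\xi_\pm,\xi_\pm)$. Then
\[
R\big(z_\pm+rL(\zeta_\pm)\big)=q_\pm(r)\,m_\pm\otimes m_\pm,\qquad q_\pm(r):=\Big(r+\frac{\eta_\pm}{l_\pm}\Big)(l_\pm-r),
\]
where $\max\{\sqrt{\eta_\pm},c\sqrt\theta\}\le l_\pm\le2$.
\item[(iii)] There are vectors $\zeta_1,\zeta_2,\zeta_3$ defining a cell such that $\xi_\pm\cdot R'_{v_\pm}(L(\zeta_i))\,\xi_\pm\ge c$ for $i=1,2,3$ and for both signs.
\end{itemize}
\end{lemma}

By (ii), the state $z_\pm$ lies on the segment between a nearby phase, given by $r=-\eta_\pm/l_\pm$, and a distant one, given by $r=l_\pm$.

\begin{proof}
Let $\delta_0\in(0,\frac12]$ be a universal constant, to be fixed in Step 3. All objects are covariant under rotations of the plane. If $|v|\ge\delta_0$, we may therefore assume that $v=|v|e_1$. If $|v|<\delta_0$, we assume instead that $R$ is diagonal with $R_{11}\ge R_{22}$.

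\emph{Step 1: Proof of {\rm (i)}.} Let $\kappa:=32/\theta$ and $\zeta_0:=(\kappa-v_1,e_1)$. The velocity component of $L(\zeta_0)$ is $e_2$, and \eqref{eq:exp} gives
\[
R^a:=R(z+aL(\zeta_0))=R-\kappa a\,e_1\odot e_2-(2av_2+a^2)\,e_2\otimes e_2 .
\]
Let $|a|\le2\eta/\kappa=\theta\eta/16$. Since $R_{22}\ge\theta\eta$, we have $R^a_{11}=R_{11}$ and $\frac45R_{22}\le R^a_{22}\le\frac65R_{22}$. Recall that $|R_{12}|\le\eta/2$. For $a=\pm2\eta/\kappa$ we get $|R^a_{12}|\ge\frac32\eta$, and thus $\det R^a<0$. As $U$ is convex, $R^a>0$ holds precisely on an interval $(a_-,a_+)\ni0$, and $|a_\pm|\le\theta\eta/16$. From $R\ge\theta\eta\Id$ we also get $|a_\pm|\ge\theta\eta/(\kappa+3)\ge c\theta^2\eta$.

The interval $(a_-,a_+)$ contains $R_{12}/\kappa$, where $R^a$ is diagonal. Hence $R^{a_\pm}_{12}=\mp(R_{11}R_{22}^{a_\pm})^{1/2}$. The kernel of $R^{a_\pm}$ is therefore spanned by
\begin{equation}\label{eq:kernel}
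\hat\xi_\pm=(\sin\psi_\pm,\pm\cos\psi_\pm),\qquad\text{where }\psi_\pm\text{ is acute and }\tan^2\psi_\pm=R_{22}^{a_\pm}/R_{11}.
\end{equation}
We choose $\xi_\pm\in\{\hat\xi_\pm,-\hat\xi_\pm\}$ such that $v_\pm\cdot m_\pm\le0$. Then (i) holds.

\emph{Step 2: Proof of {\rm (ii)}.} We have $L(\zeta_\pm)=(m_\pm,(v_\pm\cdot\xi_\pm)\,\xi_\pm\odot m_\pm)$. By \eqref{eq:exp},
\[
R\big(z_\pm+rL(\zeta_\pm)\big)=\big(\eta_\pm+2r|v_\pm\cdot m_\pm|-r^2\big)\,m_\pm\otimes m_\pm .
\]
Let $l_\pm$ be the positive root of the polynomial in brackets. Then $l_\pm\ge|v_\pm\cdot m_\pm|+\sqrt{\eta_\pm}$, and $l_\pm\le2$ because $|v_\pm+l_\pm m_\pm|=1$. If $|v|<\delta_0$, then $\eta_\pm\ge c$ and we are done. Otherwise we use $|v_\pm-v|\le\theta\eta/16\le\sqrt{\eta_\pm}$ and $\cos^2\psi_\pm=R_{11}/\eta_\pm\ge\theta/2$ to find $l_\pm\ge|v\cdot m_\pm|\ge\delta_0\sqrt{\theta/2}$.

\emph{Step 3: Proof of {\rm (iii)}.} The linear functionals $\Gamma_\pm(N):=\xi_\pm\cdot R'_{v_\pm}(N)\xi_\pm$ have universally bounded norm. It suffices to find one vector $\zeta$ with $|\zeta|\le C$ and $\Gamma_\pm(L(\zeta))\ge c$. Indeed, we can then choose $\zeta_1,\zeta_2,\zeta_3$ in a ball of universal radius around $\zeta$.

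Suppose first that $R_{22}\le R_{11}/2$. Then $\tan^2\psi_\pm\le3/5$, and $N:=(0,{\rm diag}(-1,1))$ satisfies $\Gamma_\pm(N)=\cos2\psi_\pm\ge1/4$. For $\zeta=(-1/(2r^2),r,r)$ we have $|L(\zeta)-N|\le Cr^3$, and it is enough to fix $r>0$ small.

Suppose now that $R_{22}>R_{11}/2$. Then $\sin\psi_\pm\ge1/2$. For $\zeta=(0,e_2)$ we have $L(\zeta)=(-e_1,0)$, and \eqref{eq:kernel} yields
\[
\Gamma_\pm(L(\zeta))=2\sin\psi_\pm\,\big(v\cdot\hat\xi_\pm+|a_\pm|\cos\psi_\pm\big).
\]
If $|v|\ge\delta_0$, the term in brackets is at least $\delta_0/2$. If $|v|<\delta_0$, then $\theta\ge1/3$, $\eta\ge3/4$, and $\tan^2\psi_\pm\le6/5$. Thus $|a_\pm|\cos\psi_\pm\ge c_1$, where $c_1>0$ is universal and independent of $\delta_0$. The choice $\delta_0:=\min\{c_1/2,1/2\}$ completes the proof.
\end{proof}

The next lemma is the linearization announced in the introduction. It holds along the entire segment, and in particular at both phases.

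\begin{lemma}[Stress along the segment]\label{lem:pos}
There are universal constants $A\ge1$ and $\eps_0\in(0,1)$ with the following property. Let $0<\eps\le\eps_0$, $g_0,\dots,g_3\in[0,1]$, and $\sigma:=g_0+\dots+g_3$. Fix a sign $\pm$, and suppose that $r=0$ or $q_\pm(r)\ge A\eta\sigma$. Then the state
\begin{equation}\label{eq:model}
\hat z:=z_\pm+rL(\zeta_\pm)+g_0(z-z_\pm)+\eps\theta\eta\sum\nolimits_{i=1}^3g_iL(\zeta_i)
\end{equation}
satisfies $R(\hat z)\ge c\,\eps\theta\eta\sigma\,\Id$ and $\eta(\hat z)\le q_\pm(r)+C\eta\sigma$.
\end{lemma}

\begin{proof}
We write $m$, $\xi$, $q$ for $m_\pm$, $\xi_\pm$, $q_\pm(r)$. Since $q\ge0$, we have $|r|\le2$. Let
\[
\mu_1:=\theta\eta g_0,\qquad \mu_2:=\eps\theta\eta(g_1+g_2+g_3),\qquad \mu:=\mu_1+\mu_2,
\]
so that $\eps\theta\eta\sigma\le\mu\le\eta\sigma$. Denote by $Y$ the last term in \eqref{eq:model} and by $b_2$ its velocity component. Set $b_1:=v-v_\pm$ and $b:=g_0b_1+b_2$. Then $g_0|b_1|\le\mu_1$ and $|Y|\le C\mu_2\le C\eps$. Applying \eqref{eq:exp} at $z_\pm+rL(\zeta_\pm)$ and at $z_\pm$, we find
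\[
R(\hat z)=(q-g_0\eta_\pm)\,m\otimes m+g_0R+R'_{v_\pm}(Y)-r\,m\odot b+\big(g_0\,b_1\otimes b_1-b\otimes b\big).
\]
The bound for $\eta(\hat z)$ follows by taking the trace.

The last bracket equals $g_0(1-g_0)b_1\otimes b_1-g_0b_1\odot b_2-b_2\otimes b_2$, which is bounded below by $-C\eps\mu\Id$. Moreover, $g_0R\ge\mu_1\Id$. Let $X$ be a unit vector and $X_m:=X\cdot m$. By Lemma \ref{lem:split}(iii) and $(X\cdot\xi)^2\ge1-|X_m|$, we have $X\cdot R'_{v_\pm}(Y)X\ge c\mu_2-C\mu_2|X_m|$. If $\eps_0$ is small, Young's inequality thus yields
\[
X\cdot R(\hat z)X\ge c_2\mu+\big(q-g_0\eta_\pm-C(|r|\mu_1+\mu_2)\big)X_m^2
\]
with a universal constant $c_2>0$. If $q\ge A\eta\sigma$ and $A$ is large, the coefficient of $X_m^2$ is nonnegative. If $r=0$, it equals $(1-g_0)\eta_\pm-C\mu_2$. For $\eps_0$ small, this is nonnegative when $g_0\le1/2$, and it is at least $-c_2\mu_1/2$ when $g_0\ge1/2$.
\end{proof}

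\section{Construction of local perturbations}\label{sec:local}

Here we prove Proposition \ref{prop:step}. We first build a piecewise smooth perturbation, and then make it piecewise constant with the following lemma. Its proof is given at the end of the section.

\begin{lemma}[Piecewise cubic replacement]\label{lem:flat}
Let $Q\subset\R^3$ be an open cube of side $r$, let $\psi\in C^4(Q)$ satisfy $|\nabla^4\psi|\le\mu/r$, and let $\kappa\in(0,1)$. There exist $\varphi\in W^{3,\infty}(\R^3)$ vanishing outside $Q$ and an open set $\omega\subset Q$ of full measure such that $\nabla^3(\psi+\varphi)$ is locally constant in $\omega$ and
\[
|\nabla^3\varphi|\le\kappa\mu,\qquad \ms(\omega)\le C_s\kappa^{-1}r^{3-s}\quad\text{for all }s\in(0,1).
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:step}]
We use the objects of Lemma \ref{lem:split}. The symbol $\Theta$ stands for $\theta^{-C}$, with a universal exponent which may grow from line to line. As $\theta\le1/2$, it absorbs universal constants. We set
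\[
D_k:=\{|\zeta_i\cdot y|<1-kh,\ i=1,2,3\}\quad\text{for }k=0,1,2,\qquad D:=D_0 .
\]
The potential is defined in Steps 1--3 and estimated in Steps 4--5. In Step 6 it is made piecewise cubic.

\emph{Step 1: Profiles.} Fix a smooth nondecreasing function $\Phi$ with $\Phi(r)=r$ for $r\le1/2$ and $\Phi(r)=1$ for $r\ge1$. The function $\varsigma(r):=\Phi\big(\cosh(r/\beta)/\cosh(1/\beta-1)\big)$ takes values in $(0,1]$, equals $1$ for $|r|\ge1-\beta$, and satisfies
\begin{equation}\label{eq:profile}
|\varsigma^{(j)}|\le C\beta^{-j}\varsigma\quad\text{for }j\le4,\qquad \varsigma(r)\le Ce^{-(1-|r|)/\beta}\quad\text{for }|r|\le1 .
\end{equation}
Let $g(r):=\varsigma(r/(1-2h))$, and let $G$ be defined by $G'''=g$ and $G(0)=G'(0)=G''(0)=0$. Since $\beta\le h$, we have $g(r)\le Ce^{-(1-|r|)/h}$ on $[-1,1]$. Hence
\begin{equation}\label{eq:G}
|G^{(j)}|\le Ch^{3-j}\quad\text{on }[-1,1],\qquad j\le3 .
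\end{equation}

Let $\ell\in(0,h]$, to be chosen in Step 4. We divide $\R$ into consecutive intervals, alternately of type $+$ and $-$, those of type $\pm$ having length $\ell|a_\mp|/(a_+-a_-)\ge\ell/\Theta$. On an interval $I$ of type $\pm$ with midpoint $r_I$ we set
\[
\hat g(r):=\varsigma\big(2(r-r_I)/|I|\big),\qquad f(r):=a_\pm(1-\hat g(r)).
\]
Both functions are smooth and $\ell$-periodic, and $f$ has mean zero. So there is an $\ell$-periodic function $F$ with
\begin{equation}\label{eq:F}
F'''=f,\qquad |F^{(j)}|\le\eta\,\ell^{3-j},\qquad j\le3 .
\end{equation}
We call the sets $\{\zeta_0\cdot y\in I\}$ \emph{slabs}. From now on, $\pm$ denotes the type of the slab which contains $y$. We define
\[
g_0(y):=\hat g(\zeta_0\cdot y),\qquad g_i(y):=g(\zeta_i\cdot y)\ \ (i=1,2,3),\qquad \sigma:=g_0+\dots+g_3\in(0,4].
\]
Then $\sigma\ge1$ outside $D_2$ and on the boundaries of the slabs. With $\Lambda:=\Theta/(\beta\ell)$, \eqref{eq:profile} gives
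\begin{equation}\label{eq:sigma}
\sum\nolimits_{i=0}^3|\nabla^jg_i|\le\Lambda^j\sigma,\qquad 1\le j\le4 .
\end{equation}

\emph{Step 2: The coarse laminate.} Choose $\chi_0\in C_c^\infty(D_1;[0,1])$ with $\chi_0=1$ on $D_2$, and $\chi_1\in C_c^\infty(D;[0,1])$ with $\chi_1=1$ on $D_1$, such that $|\nabla^j\chi_k|\le Ch^{-j}$ for $j\le4$. We set
\[
\phi_0(y):=\chi_0(y)F(\zeta_0\cdot y)+\eps\theta\eta\,\chi_1(y)\sum\nolimits_{i=1}^3G(\zeta_i\cdot y).
\]
By \eqref{eq:G}, $|L\phi_0|\le C\eps\theta\eta$ in $D\setminus D_1$. We fix a universal $\eps\le\eps_0$ so small that
\begin{equation}\label{eq:outer}
R(z+L\phi_0)\ge\tfrac12\theta\eta\,\Id\quad\text{and}\quad\eta(z+L\phi_0)\le2\eta\qquad\text{in }D\setminus D_1 .
\end{equation}
In $D_1$ we have, with $\tilde g_0:=1-\chi_0(1-g_0)$,
\begin{equation}\label{eq:coarse}
z+L\phi_0=z_\pm+\tilde g_0(z-z_\pm)+\eps\theta\eta\sum\nolimits_{i=1}^3g_iL(\zeta_i)+\mathcal R_0 .
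\end{equation}
The remainder $\mathcal R_0$ vanishes in $D_2$, and $|\mathcal R_0|\le\Theta\eta\ell/h$ by \eqref{eq:F}.

\emph{Step 3: Thin layers.} Let $\chi\colon\R\to[0,1]$ be smooth, with $\chi=1$ on $(-\infty,\frac1{8A}]$ and $\chi=0$ on $[\frac1{5A},\infty)$. The set $O:=\{\sigma<\frac1{4A}\}$ is contained in $D_2$ and does not meet the boundaries of the slabs. On $O$ we have $A\eta\sigma\le\eta_\pm/2$, and we define
\[
r_0:=-\chi(\sigma)\,\frac{\eta_\pm-A\eta\sigma}{l_\pm},\qquad r_1:=l_\pm-\frac{A\eta\sigma}{l_\pm},\qquad \lambda:=\frac{-r_0}{r_1-r_0}.
\]
We extend $\lambda$ smoothly by zero. Since $l_\pm^2\ge\eta_\pm$, we have $r_1\ge l_\pm/2\ge c\sqrt\theta$. Together with \eqref{eq:sigma}, this gives
\begin{equation}\label{eq:lambda}
0\le\lambda<1,\qquad\lambda\le\Theta\eta,\qquad|\nabla^j(r_1-r_0)|+|\nabla^j\lambda|\le\Theta\eta\sigma\Lambda^j\quad\text{in }O,\quad 1\le j\le4 .
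\end{equation}
By the formula for $q_\pm$, we have $A\eta\sigma\le q_\pm(r_1)\le2A\eta\sigma$. Where $\chi(\sigma)=1$, we have $q_\pm(r_0)=q_\pm(r_1)$. Elsewhere $\sigma\ge\frac1{8A}$, and $q_\pm(r_1)\le q_\pm(r_0)\le\eta_\pm$ because $q_\pm$ is increasing on $(-\infty,0]$. Therefore
\begin{equation}\label{eq:q}
A\eta\sigma\le q_\pm(r_k)\le C\eta\sigma\quad\text{in }O,\qquad k=0,1 .
\end{equation}

Let $B\in W^{3,\infty}(\R)$ be the $1$-periodic function with $B(r)=-\frac1{24}r^2(1-r)^2$ on $[0,1]$. Off the integers we have $B''''=-1$. The difference $B'''(r)-B'''(r-\lambda)$ equals $1-\lambda$ if $r\in(0,\lambda)+\Z$, and $-\lambda$ for almost every other $r$. For a frequency $\nu\ge\Lambda$ we set
\[
\phi_1(y):=\nu^{-3}(r_1-r_0)\big(B(\nu\zeta_\pm\cdot y)-B(\nu\zeta_\pm\cdot y-\lambda)\big)\quad\text{in }O,
\]
and $\phi_1:=0$ elsewhere. As $\lambda=0$ near $\partial O$, we have $\phi_1\in W^{3,\infty}(\R^3)$.

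We expand $\nabla^k\phi_1$ for $k=3,4$, away from the surfaces on which an argument of $B$ is an integer. By \eqref{eq:lambda}, a term in which a total of $j\ge1$ derivatives fall on $r_1-r_0$ and $\lambda$ is bounded by $\Theta\eta\sigma\Lambda^j\nu^{k-j-3}$. The term with $j=0$ vanishes for $k=4$. Consequently,
\begin{equation}\label{eq:fine}
L\phi_1=r(y)L(\zeta_\pm)+\mathcal R_1,\qquad|\mathcal R_1|\le\Theta\eta\sigma\Lambda/\nu,\qquad|\nabla^4\phi_1|\le\Theta\eta\sigma\Lambda .
\end{equation}
Here $r(y)=r_1(y)$ in the union of \emph{thin layers}
\[
T:=\{y\in O\colon\nu\zeta_\pm\cdot y\in(0,\lambda(y))+\Z\},
\]
while $r(y)=r_0(y)$ in $O\setminus T$ and $r(y)=0$ outside $O$.

\emph{Step 4: Estimates for the stress.} Let $\psi:=\phi_0+\phi_1$ and $\tilde z:=z+L\psi$. By \eqref{eq:coarse} and \eqref{eq:fine}, in $D_1$ the state $\tilde z-\mathcal R_0-\mathcal R_1$ has the form \eqref{eq:model}, with $\tilde g_0$ in place of $g_0$. The two functions agree in $D_2$. In $D_1\setminus D_2$, both $\sigma$ and $\tilde g_0+g_1+g_2+g_3$ lie in $[1,4]$. Lemma \ref{lem:pos} applies in $O$ by \eqref{eq:q}. It applies outside $O$ because $r=0$ there, and in that case $q_\pm(0)\le2\eta\le C\eta\sigma$.

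We now choose $\ell:=\theta^{C_1}h$ and then $\nu:=\theta^{-C_2}\Lambda$, with large universal exponents. In this way $|\mathcal R_0|+|\mathcal R_1|$ is an arbitrarily small universal multiple of $\theta\eta\sigma$, and
\begin{equation}\label{eq:nu}
|\nabla\lambda|\le\nu/2,\qquad (\beta h)^{-1}\le\nu\le\Theta(\beta h)^{-1}.
\end{equation}
Since $R(\cdot)$ is Lipschitz on bounded sets, Lemma \ref{lem:pos} and \eqref{eq:outer} yield
\begin{equation}\label{eq:stress}
R(\tilde z)\ge c\,\theta\eta\sigma\,\Id\quad\text{and}\quad\eta(\tilde z)\le C\eta\sigma\qquad\text{a.e.\ in }D .
\end{equation}
In $D\setminus T$ we have $|\tilde z-z|\le\Theta\eta$, and the volume of $T$ is at most $C\sup\lambda\le\Theta\eta$. As $U$ is bounded, we get
\begin{equation}\label{eq:L1}
\int_D|\tilde z-z|\dy\le\Theta\eta .
\end{equation}

\emph{Step 5: The partition.} We define an open set $\omega'$ by removing from $D$
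\begin{itemize}
\item the six planes $\{|\zeta_i\cdot y|=1-2h\}$ and the boundaries of the slabs,
\item the intersections of $D_2$ with the surfaces $\{\nu\zeta\cdot y\in\Z\}$ and $\{\nu\zeta\cdot y-\lambda(y)\in\Z\}$, for $\zeta\in\{\zeta_+,\zeta_-\}$.
\end{itemize}
Write $d:=d_{\omega'}$. Then $d\le1/\nu$ in $D_2$ and $d\le Ch$ in $D\setminus D_2$. The function $\psi$ is smooth in $\omega'$, and we claim that
\begin{equation}\label{eq:fourth}
|\nabla^4\psi|\le\Theta\eta\sigma/d\quad\text{in }\omega' .
\end{equation}
In $D_2$ we even have $|\nabla^4\psi|\le\Theta\eta\sigma\Lambda$, by \eqref{eq:sigma} and \eqref{eq:fine}. In $D\setminus D_2$ we have $\sigma\ge1$ and $\psi=\phi_0$, so \eqref{eq:G} and \eqref{eq:F} give $|\nabla^4\psi|\le\Theta\eta\big(h^{-1}+\sum_{i=0}^3|\nabla g_i|\big)$. By \eqref{eq:profile}, $|\varsigma'(r)|\le C/(1-|r|)$ for $|r|<1$. Thus $|\nabla g_i|\le C/d$, and \eqref{eq:fourth} follows.

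Next we estimate integrals of $d^{-s}$. In $D\setminus D_2$, the function $d$ is the distance from a union of planes. This set is covered by $Ch^{-2}$ balls of radius $h$, and each doubled ball meets at most $\Theta$ of these planes. By \eqref{eq:graphs} we find
\begin{equation}\label{eq:int1}
\int_{D\setminus D_2}d^{-s}\dy\le C_s\Theta h^{1-s}.
\end{equation}
We cover $D_2$ by balls of radius $1/\nu$ with bounded overlap. By \eqref{eq:nu}, in each doubled ball $\partial\omega'$ is contained in a universally bounded number of $1$-Lipschitz graphs. By \eqref{eq:sigma}, $\sigma$ varies on each ball at most by a universal factor. Moreover, by \eqref{eq:profile} and $1/\nu\le\beta$, the integral of each $g_i^\alpha$, $0\le i\le3$, over the union of the balls is at most $C_\alpha\beta$. Hence \eqref{eq:graphs} and \eqref{eq:nu} give
\begin{equation}\label{eq:int2}
\int_{D_2}d^{-s}\dy\le C_s\nu^s\le\frac{C_s\Theta}{\beta h},\qquad\int_{D_2}\sigma^\alpha d^{-s}\dy\le C_{s,\alpha}\nu^s\beta\le C_{s,\alpha}\Theta\,\frac{\beta^{1-s}}h .
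\end{equation}

\emph{Step 6: Conclusion.} Let $Q$ be a Whitney cube of $\omega'$, with side $r_Q$. Either $Q\subset D_2$ and $r_Q\le C/\nu$, or $1\le\sigma\le4$ on $Q$. In both cases $\sigma$ is comparable on $Q$ to a constant $\sigma_Q$. By \eqref{eq:fourth}, Lemma \ref{lem:flat} applies to $\psi$ on $Q$ with $\mu=\Theta\eta\sigma_Q$. We take $\kappa=\theta^{C_3}$ and obtain $\varphi_Q$ and $\omega_Q$. We set
\[
\phi:=\psi+\sum\nolimits_Q\varphi_Q,\qquad\omega:=\bigcup\nolimits_Q\omega_Q .
\]
If the universal exponent $C_3$ is large, then $|L\varphi_Q|$ is a small multiple of $\theta\eta\sigma_Q$. Thus \eqref{eq:stress} and \eqref{eq:L1} remain true for $z'=z+L\phi$, with other constants. This proves \eqref{eq:s1} and \eqref{eq:s2}. Finally,
\[
\ms(\omega_Q)\le C_s\Theta\,r_Q^{3-s}\le C_s\Theta\int_Qd^{-s}\dy,
\]
and $\eta(z')\le C\eta\sigma_Q$ in $\omega_Q$. Summing over $Q$ and using \eqref{eq:int1} and \eqref{eq:int2}, we obtain \eqref{eq:s3} and \eqref{eq:s4}.
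\end{proof}

It remains to justify the replacement.

\begin{proof}[Proof of Lemma \ref{lem:flat}]
By scaling we may assume that $r=\mu=1$.

\emph{Step 1: Replacement outside a boundary layer.} Let $Q'$ be a cube of side $r'\le1$, let $\psi'\in C^4(Q')$ satisfy $|\nabla^4\psi'|\le M$, and let $\delta>0$ be smaller than a universal constant. Let $S$ be the spline approximation of $\psi'$ with mesh size $\delta r'$, see Appendix \ref{sec:app}. It is defined at distance larger than $C_0\delta r'$ from $\partial Q'$. Let $Q''$ be the concentric cube at distance $3C_0\delta r'$ from $\partial Q'$. Choose a cut-off function $\chi$ which equals $1$ on $Q''$, vanishes within distance $2C_0\delta r'$ from $\partial Q'$, and satisfies $|\nabla^j\chi|\le C(\delta r')^{-j}$.

We set $\varphi':=\chi(S-\psi')$. By \eqref{eq:spline}, there is a universal constant $C_*\ge1$ such that, off the mesh planes,
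\[
|\nabla^3\varphi'|\le C_*\delta M,\qquad|\nabla^4(\psi'+\varphi')|\le C_*M .
\]
Let $\omega_{\rm cub}$ and $\omega_{\rm res}$ be obtained from $Q''$ and $Q'\setminus\overline{Q''}$, respectively, by removing the mesh planes. Then $\nabla^3(\psi'+\varphi')$ is locally constant in $\omega_{\rm cub}$. Applying \eqref{eq:graphs} on balls of radius $\delta r'$, we find
\[
\ms(\omega_{\rm cub})\le C_s\delta^{-1}(r')^{3-s},\qquad\ms(\omega_{\rm res})\le C_s\delta^{1-s}(r')^{3-s}.
\]

\emph{Step 2: Iteration.} Fix a small universal $\delta_*\le1/(2C_*)$ and let $\delta_j:=\kappa\delta_*^{j+1}$. In round $0$ we apply Step 1 to $Q$ with $\delta=\delta_0$. In round $j\ge1$ we apply it with $\delta=\delta_j$ and $M=C_*^j$ on all Whitney cubes of the sets $\omega_{\rm res}$ from round $j-1$. Let $\varphi$ be the sum of all corrections, and let $\omega$ be the union of all sets $\omega_{\rm cub}$. Then $|\nabla^3\varphi|\le\sum_jC_*^{j+1}\delta_j\le\kappa$. The volume of the residual sets tends to zero, so $\omega$ has full measure. By \eqref{eq:whitney},
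\[
\ms(\omega)\le\sum_{j\ge0}C_s\delta_j^{-1}\prod_{i<j}\big(C_s\delta_i^{1-s}\big)\le\kappa^{-1}\sum_{j\ge0}(C_s/\delta_*)^{j+1}\,\delta_*^{(1-s)j(j+1)/2}.
\]
The series converges for every $s<1$.
\end{proof}

\section{Passage to the limit}\label{sec:limit}

We now iterate Proposition \ref{prop:step} and deduce the results of Section \ref{sec:main}.

\subsection{The differential inclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
System \eqref{eq:lin} is invariant under the scaling $(v,u)\mapsto(Vv(Vt,x),V^2u(Vt,x))$. We may thus assume that $V=1$, so that $\bar z\in U$. In this proof, constants may also depend on $\bar z$ and $\Omega$.

\emph{Step 1: The sequence.} We set
\[
h_j:=e^{-(j+2)^2},\qquad\beta_j:=e^{-(j+2)^{5/2}},\qquad j\ge0 .
\]
Let $z_0:=\bar z$ and $\omega_0:=\Omega$. Suppose that $z_j$ is locally constant, with values in $U$, on an open set $\omega_j\subset\Omega$ of full measure. Consider a connected component of $\omega_j$. We apply Proposition \ref{prop:step} to the value of $z_j$ on it, with $h=h_j$ and $\beta=\beta_j$, and obtain $D$, $\phi$, and $\omega$. We fill the component with sets $y_i+r_iD$ as in \eqref{eq:whitney}, and on each of them we add $(L\phi)((y-y_i)/r_i)$ to $z_j$. Doing this for all components defines $z_{j+1}$. We let $\omega_{j+1}$ be the union of all sets $y_i+r_i\omega$.

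The functions $z_j-\bar z$, extended by zero, are uniformly bounded, solve \eqref{eq:lin} in $\R^3$, and have integral zero. By \eqref{eq:s1}, we have $\theta(z_j)\ge c^j\theta(\bar z)$. Hence the factors $\theta^{-C}$ in step $j$ are at most $e^{C(j+1)}$. Note that the sequence does not depend on $s$.

\emph{Step 2: Decay of the stress.} Fix $s\in(0,1)$, and let $s':=(1+s)/2$ and $\alpha:=1-s/s'$. Define
\[
\mathcal E_j:=\int_{\omega_j}\eta(z_j)^\alpha d_{\omega_j}^{-s}\dy .
\]
Then $\mathcal E_0\le\ms(\Omega)<\infty$. By \eqref{eq:s4}, scaling, and \eqref{eq:whitney},
\[
\mathcal E_{j+1}\le C_se^{C(j+1)}\big(h_j^{1-s}+\beta_j^{1-s}/h_j\big)\,\mathcal E_j .
\]
For large $j$, the factor in front of $\mathcal E_j$ is at most $e^{-(1-s)j^2/2}$. Therefore
\begin{equation}\label{eq:decay}
\mathcal E_j\le C_se^{-(1-s)j^3/7}.
\end{equation}

\emph{Step 3: Convergence.} In the setting of Proposition \ref{prop:step}, the boundedness of $U$, H\"older's inequality, \eqref{eq:s2}, and \eqref{eq:s3} give
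\[
\int_\omega|z'-z|\,d_\omega^{-s}\dy\le C\Big(\int_\omega|z'-z|\dy\Big)^\alpha\,\mathfrak m_{s'}(\omega)^{1-\alpha}\le\frac{C_s\theta^{-C}}{\beta h}\,\eta^\alpha .
\]
We rescale this estimate and sum over the cells of step $j$. With \eqref{eq:whitney} and \eqref{eq:frac} we obtain
\[
\|z_{j+1}-z_j\|_{W^{s,1}(\R^3)}\le C_s\int_{\omega_{j+1}}|z_{j+1}-z_j|\,d_{\omega_{j+1}}^{-s}\dy\le C_se^{C(j+2)^{5/2}}\mathcal E_j .
\]
By \eqref{eq:decay} the right-hand side is summable. Hence $z_j-\bar z$ converges in $W^{s,1}(\R^3)$, for every $s<1$, to a bounded function $w$. It satisfies (i) and has integral zero. Assertion (iii) follows from the inclusion $W^{sp,1}\cap L^\infty\subset W^{s,p}$.

We have $R(\bar z+w)\ge0$ a.e.\ in $\Omega$. Since $\int_\Omega\eta(z_j)^\alpha\dy\le C\mathcal E_j\to0$, this matrix has trace zero. It therefore vanishes, which is (ii).

\emph{Step 4: Infinitely many solutions.} For $k\in\mathbb N$ we apply Steps 1--3 in the intersections of $\Omega$ with the open cubes of a grid of size $1/k$, and we let $w_k$ be the finite sum of the resulting functions. Each $w_k$ satisfies (i)--(iii) and has mean zero on every cube of the grid. Thus $w_k\to0$ weakly* in $L^\infty$. On the other hand, $|w_k|\ge\dist(\bar z,K)>0$ a.e.\ in $\Omega$. So the sequence contains infinitely many different functions.
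\end{proof}

\subsection{The Euler equations}

\begin{proof}[Proof of Theorem \ref{thm:comp}]
We argue as in \cite{CDK}. Let $w=(\tilde v,\tilde u)$ be given by Theorem \ref{thm:main} and Remark \ref{rem:unbounded} for the data in Definition \ref{def:fan}. We set $(\rho,v):=(\rho_1,\bar v+\tilde v)$ in $\Omega$, and $(\rho,v):=(\rho^\pm,v^\pm)$ on its two sides. By Theorem \ref{thm:main}(ii), the quantities $\rho$, $\pi(\rho)$, and $E$ are those of the subsolution. The quantities $\rho v$, $\rho v\otimes v$, and $(E+\pi(\rho))v$ differ from those of the subsolution by $\rho_1\tilde v$, by $\rho_1\tilde u$, and by a constant multiple of $\tilde v$. Since $w$ solves \eqref{eq:lin} in $\R^3$ and vanishes for $t<0$, these differences do not contribute to the weak forms of \eqref{eq:comp} and \eqref{eq:entropy}. The regularity follows from Theorem \ref{thm:main}(iii), because characteristic functions of convex sets belong to $W^{s,p}_{\rm loc}$ for $sp<1$.
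\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:incomp}]
For (a), we apply Theorem \ref{thm:main} with $V=1$ and $\bar z=0$. Then $u=v\otimes v-\frac12\chi_\Omega\Id$, so \eqref{eq:lin} becomes \eqref{eq:incomp} with $\pi=-\frac12\chi_\Omega$. The formula for $\mathcal D(v,\pi)$ holds because $\frac12|v|^2+\pi=0$.

For (b), let $0<V\le1$, $0<\mu<V^2/2$, and $\Omega:=\{|x_2|<\mu t\}$. The state $\bar z:=(0,-\mu\,e_1\odot e_2)$ satisfies \eqref{eq:sub}. Let $(\tilde v,\tilde u)$ be given by Remark \ref{rem:unbounded}, and set
\[
v^0:={\rm sign}(x_2)(1-\chi_\Omega)e_1,\qquad v:=v^0+\tilde v,\qquad\pi:=-\tfrac{V^2}2\chi_\Omega .
\]
Then $v\otimes v+\pi\Id=v^0\otimes v^0-\mu\chi_\Omega\,e_1\odot e_2+\tilde u$. Since $\partial_tv^0_1=\mu\,\partial_2\chi_\Omega$ for $t>0$, equations \eqref{eq:incomp} hold with the required initial datum. The energy flux equals $\frac12v^0$ and is divergence free. Thus $\mathcal D(v,\pi)=\frac12(V^2-1)\,\partial_t\chi_\Omega\le0$.
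\end{proof}

\appendix
\section{Distance integrals and box splines}\label{sec:app}

\subsection*{Distance integrals}
The quantity $\ms$ is additive on disjoint open sets, and $\ms(r\omega)=r^{3-s}\ms(\omega)$. It is finite for bounded Lipschitz sets, and $\ms(\omega\cap\omega')\le\ms(\omega)+\ms(\omega')$.

Let $D$ be a cell or the unit cube, and let $\omega$ be bounded and open. Up to a null set, $\omega$ is a countable disjoint union of sets $y_i+r_iD$ on which $d_\omega$ is comparable to $r_i$. This is the Whitney decomposition \cite[Chapter VI]{Stein} after a linear change of variables. In particular,
\begin{equation}\label{eq:whitney}
\sum\nolimits_ir_i^{3-s}\le C\,\ms(\omega).
\end{equation}

Suppose that the part of a closed set $\Sigma$ in a ball $B_{2\varrho}$ is contained in $n$ graphs of $1$-Lipschitz functions, each in its own orthonormal frame. Integrating in the vertical direction of each graph, we get
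\begin{equation}\label{eq:graphs}
\int_{B_\varrho}\dist(y,\Sigma)^{-s}\dy\le C_s(n+1)\varrho^{3-s}.
\end{equation}

Let $f$ be locally constant in $\omega$ and zero outside. If $f(y)\neq f(y')$, then $|y-y'|\ge\max\{d_\omega(y),d_\omega(y')\}$. Hence
\begin{equation}\label{eq:frac}
\int_{\R^3}\int_{\R^3}\frac{|f(y)-f(y')|}{|y-y'|^{3+s}}\dy'\dy\le2\int_\omega|f(y)|\int_{\{|y'-y|\ge d_\omega(y)\}}\frac{{\rm d}y'}{|y-y'|^{3+s}}\dy\le C_s\int_\omega|f|\,d_\omega^{-s}\dy .
\end{equation}

\subsection*{Box splines}
Let $\mathcal M$ be the box spline with the six directions $(1,k,k^2)$, $k=0,\dots,5$, any three of which are linearly independent. We use the following facts from \cite[Chapters I and III]{dHR}.
\begin{itemize}
\item $\mathcal M$ has compact support and is of class $C^2$.
\item It is a polynomial of degree at most three on each component of the complement of the \emph{mesh}. The mesh is the locally finite union of the planes through points of $\Z^3$ which are parallel to two of the directions.
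\item There is a finite linear combination $\mathcal P$ of point evaluations such that $f\mapsto\sum_{k\in\Z^3}\mathcal P(f(\cdot+k))\,\mathcal M(\cdot-k)$ reproduces all polynomials of degree at most three.
\end{itemize}
Let $S$ be the result of applying this operator, rescaled to mesh size $\varrho$, to a function $f$ of class $C^4$. Near a point $y$, it only involves the values of $f$ in $B_{C_0\varrho}(y)$, where $C_0$ is universal. Subtracting the Taylor polynomial of $f$ of degree three at $y$, we obtain, off the mesh planes,
\begin{equation}\label{eq:spline}
|\nabla^j(S-f)(y)|\le C\varrho^{4-j}\sup_{B_{C_0\varrho}(y)}|\nabla^4f|,\qquad0\le j\le4 .
\end{equation}

\end{document}
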